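\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcX}{\mathcal X}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Anderson--Bernoulli localization at all energies]
{Anderson--Bernoulli Localization at All Energies in Dimensions $d\geq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
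We prove spectral and dynamical localization on the whole spectrum for two
multidimensional models with Bernoulli disorder. The first is the model on
$\Z^2$ with large coupling $\lambda$ and a generic periodic background, whose
size may tend to zero as $\lambda\to\infty$. The second is the model on $\Z^d$,
$d\geq2$, with any nonzero coupling and weak transverse hopping.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The Anderson model is the operator $\Delta+\lambda\omega$ on $\ell^2(\Z^d)$ with
i.i.d.\ site variables $\omega_x$. If their law has a bounded density, the whole
spectrum is localized for large $\lambda$ \cite{FS83,vDK89,AM93}, and H\"older
continuity of the law is enough \cite{CKM87}. These proofs rest on a Wegner
estimate obtained by averaging over one site. In the Anderson--Bernoulli model
(ABM) each $\omega_x$ takes two values, and such averaging gives no small
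probability. Since the work of Bourgain and Kenig \cite{BK05} in the continuum,
the usual substitute has been quantitative unique continuation (QUC) together
with Sperner's theorem.

When $d=1$, Carmona, Klein and Martinelli \cite{CKM87} used transfer matrices to
prove localization of the ABM at all energies and all couplings.

When $d=2$, Ding and Smart \cite{DS20} proved localization near the spectral
edge. Li \cite{Li22} then treated the symmetric ABM at large disorder. His
theorem covers the spectrum outside small neighbourhoods of finitely many
exceptional energies. For the uniform law, pure point spectrum at every disorder
is claimed in the preprint \cite{OAI26}, by an argument that uses the continuity
of that law.

When $d\geq3$, edge localization was proved by Li and Zhang \cite{LZ22} for
$d=3$. With the higher-dimensional ABM in view, Liu, Shi and Zhang \cite{LSZ26}
established a deterministic QUC estimate on $\Z^d$. Li, Liu and Zhang
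\cite{LLZ26} then obtained edge localization in every dimension from a
probabilistic QUC estimate. For discrete laws, Imbrie \cite{Imb21} proved
localization on the whole spectrum at large disorder, provided that the potential
takes a sufficiently large number of values.

Thus, for $d\geq2$, each of these theorems on the ABM leaves out part of the
spectrum. At large disorder the difficulty is easy to locate. The sites with a
given value of $\omega$ form clusters, and a given finite cluster recurs with
positive density. All its copies have the same eigenvalues up to
$O(\lambda^{-1})$, which is also the size of the tunnelling between neighbouring
copies. Near these eigenvalues, increasing $\lambda$ produces no small parameter.

We show that Li's exceptional energies disappear after a generic periodic
perturbation of size $\lambda^{-\tau}$, for any $\tau<1$. The same holds in every
dimension for each finitely supported law whose atoms are below the percolation
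threshold. We also prove localization at all energies for the anisotropic ABM, in
every dimension and at every coupling. To our knowledge, the latter is the first
such result in dimension $d\geq2$ for an i.i.d.\ two-valued potential and
translation-invariant hopping.

We do not prove localization at all energies for the isotropic ABM without a
background. That problem remains open, even on $\Z^2$ at large disorder.

Both results follow from a Wegner estimate which needs no free sites, no
monotonicity, and no unique continuation beyond the cone property. We count the
large eigenvalues of the Green function compressed to a decreasing family of
regions. The count is monotone and bounded, so it is constant along most of the
family. Wherever it is constant, one more layer of the potential has a definite
chance of destroying the resonance. This argument has several precursors. Imbrie
\cite{Imb21} moves resonant eigenvalues by using an influential site in each of a
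sequence of shells. Ding and Smart \cite{DS20} pigeonhole on eigenvalue counts.
Revealing the potential in order while tracking a dimension or a volume is central
in \cite{LLZ26,GN26}. The use of percolation at the initial scale comes from
\cite{Li22}.

\section{Main results}\label{sec:main}

Throughout, $d\geq2$. We drop the constant diagonal of the Laplacian and write
\[
 (\Delta_iu)(x)=u(x+e_i)+u(x-e_i),\qquad \Delta=\Delta_1+\cdots+\Delta_d .
\]

\begin{Def}
A random operator $H$ on $\ell^2(\Z^d)$ is \textbf{completely localized} if
\begin{itemize}
\item[(1)] almost surely, $\ell^2(\Z^d)$ has an orthonormal basis of
exponentially decaying eigenfunctions of $H$;
\item[(2)] there are $C,\zeta>0$ such that, for all $x,y\in\Z^d$,
\[
 \E\sup_{t\in\R}\big|\langle\delta_x,e^{-itH}\delta_y\rangle\big|
 \leq C\exp(-|x-y|^{\zeta}).
\]
\end{itemize}
\end{Def}

\subsection{Large disorder}
The real potentials which are invariant under $q\Z^d$ form a vector space of
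dimension $q^d$. A property holds for \textbf{generic} $q$-periodic $W$ if it
holds outside the zero set of a nonzero polynomial on this space. Consider
\begin{equation}\label{eq:model}
 H=\Delta+\lambda\omega+\varepsilon W .
\end{equation}

\begin{thm}\label{thm:plane}
Let $d=2$, let the $\omega_x$ be i.i.d.\ with
$\P(\omega_x=0)=\P(\omega_x=1)=\frac12$, and let $0<\tau<1$. For every
sufficiently large $q$ and generic $q$-periodic $W$ there are
$\varepsilon_0,\lambda_0>0$ such that \eqref{eq:model} is completely localized
whenever
\[
 \lambda\geq\lambda_0,\qquad \lambda^{-\tau}\leq\varepsilon\leq\varepsilon_0 .
\]
\end{thm}

This is a case of the next theorem, in which $p_c(\Z^d)$ is the critical
probability of site percolation.

\begin{thm}\label{thm:large}
The conclusion of Theorem~\ref{thm:plane} holds on $\Z^d$ whenever the $\omega_x$
are i.i.d., take finitely many real values, and satisfy
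\begin{equation}\label{eq:subcritical}
 \max_a\P(\omega_0=a)<p_c(\Z^d).
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Apply Theorem~\ref{thm:large} and Higuchi's inequality $p_c(\Z^2)>\frac12$
\cite{Hig82}.
\end{proof}

\begin{rmk}
Since $p_c(\Z^d)\geq1/(2d-1)$, condition \eqref{eq:subcritical} holds for $2d$
equally likely values. The exceptional polynomial has algebraic coefficients, so
any $W$ whose $q^d$ values are algebraically independent is admissible.
\end{rmk}

\subsection{Arbitrary disorder}
The next result has no background potential and no percolation hypothesis.

\begin{thm}\label{thm:chains}
Let the $\omega_x$, $x\in\Z^d$, be i.i.d., nonconstant, and take finitely many
real values. For every $\lambda\neq0$ there is $\kappa_0>0$ such that
\[
 H=\Delta_1+\kappa(\Delta_2+\cdots+\Delta_d)+\lambda\omega
\]
is completely localized for all real $\kappa$ with $|\kappa|\leq\kappa_0$.
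\end{thm}

\subsection{A criterion at one scale}
Both models have the form
\[
 H=T+V,\qquad T=\Delta_1+\sum_{i=2}^dt_i\Delta_i,\qquad t_i\in[-1,1],
\]
and satisfy the following assumption with some $\Theta\geq10d$ and $\varrho>0$.
\begin{itemize}
\item[\textbf{(A)}] The $V_x$ are independent. Each takes finitely many values.
These values lie in $[-\Theta/4,\Theta/4]$, are at least $\Theta^{-1}$ apart, and
have probability at most $1-\varrho$ each.
\end{itemize}
The spectra of $H$ and of all its restrictions then lie in
$I=[-\Theta/2,\Theta/2]$.

\begin{Def}
A cube $Q$ of side $\ell$ is \textbf{$(m,E)$-good} if $E\notin\spec H_Q$ and
\begin{equation}\label{eq:good}
 \|G_Q(E)\|\leq\Theta^{\sqrt\ell},\qquad
 |G_Q(E)(x,y)|\leq\Theta^{-m|x-y|}\quad\text{for }|x-y|\geq\ell/4 .
\end{equation}
Otherwise it is \textbf{bad}. The \textbf{defect set}
$\mcD_{\ell,m}(\Lambda,E)$ is the union of the bad cubes of side $\ell$ contained
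in $\Lambda$.
\end{Def}

\begin{thm}\label{thm:criterion}
Put $\alpha=8d+24$. There is $\ell_*=\ell_*(d,\varrho)$ with the following
property. Assume \textup{(A)}, let $\ell\geq\ell_*$ be an integer, and put
$m=\ell^{-1/4}$. Suppose that
\begin{equation}\label{eq:criterion}
 \P\big(\#\mcD_{\ell,m}(\Lambda,E)>\ell^{d+2}\big)\leq\exp(-\ell^{1/10})
\end{equation}
for every $E\in I$ and every cube $\Lambda$ of side $\ell^\alpha$. Then $H$ is
completely localized.
\end{thm}

Two features of this criterion matter for Theorem~\ref{thm:large}. The scale
$\ell_*$ does not depend on $\Theta$, so $\ell$ can be fixed before
$\lambda\to\infty$. Also, an individual cube may be bad with probability of order
one. This happens in \eqref{eq:model} when $E$ is the eigenvalue of a small
cluster at a particular position.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains three deterministic lemmas. The Wegner estimate
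is proved in Section~\ref{sec:wegner}, and Theorem~\ref{thm:criterion} in
Section~\ref{sec:criterion}. We verify \eqref{eq:criterion} for the two models in
Sections~\ref{sec:large} and~\ref{sec:chains}.

\subsection{Notations}
\begin{itemize}
\item $|x|$ is the maximum norm on $\Z^d$, and $x_1$ is the first coordinate of
$x$. We write $\|\cdot\|$ for the $\ell^2$ norm and the operator norm.
\item A cube of side $L$ is a product of $d$ intervals of $L$ integers each.
\item $H_Q$ and $\Delta_Q$ are the restrictions to $\ell^2(Q)$, and
$G_Q(E)=(H_Q-E)^{-1}$. Functions on a subset are extended by zero.
\item A maximum over the empty set is zero.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim} and~\ref{sec:wegner} we assume (A), we let $\Lambda$
be a cube of side $L$, and
\begin{equation}\label{eq:parameters}
 \ell^\alpha\leq L\leq\ell^{\alpha^2},\qquad
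 \tfrac12\ell^{-1/4}\leq m\leq1,\qquad
 m'=m-\ell^{-1/2},\qquad M=\ell^{d+2}.
\end{equation}
The integer $\ell$ is large in terms of $d$ and $\varrho$ only. Since
$\Theta\geq20$, every fixed power of $L$ is then less than
$\Theta^{\sqrt\ell/10}$, uniformly in $\Theta$.

\subsection{The cone property}
The following fact is standard; see, e.g., \cite[Section 2]{LZ22}. It uses only
the hopping in the direction $e_1$.

\begin{lem}[Cone property]\label{lem:cone}
Let $E\in I$, $u\in\ell^2(\Lambda)$ and $h=(H_\Lambda-E)u$. Let $\sigma=\pm1$ and
suppose that $x$ and $x+2k\sigma e_1$ lie in $\Lambda$. Then there are points
$x^0=x,x^1,\ldots,x^k$ in $\Lambda$ with
\[
 \sigma(x^j_1-x^{j-1}_1)\in\{1,2\},\qquad |x^j-x^{j-1}|\leq2,\qquad
 |u(x)|\leq\Theta^j\big(|u(x^j)|+\|h\|\big).
\]
\end{lem}

\begin{proof}
In the equation at $x+\sigma e_1$, the coefficient of $u(x)$ is $1$. The moduli
of the other coefficients sum to at most $3\Theta/4+2d-1\leq\Theta$. Let $x^1$
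maximize $|u|$ among the other sites of $\Lambda$ in this equation. Then
$|u(x)|\leq\Theta|u(x^1)|+\|h\|$, and hence
$|u(x)|+\|h\|\leq\Theta(|u(x^1)|+\|h\|)$. Now iterate.
\end{proof}

\subsection{Decay away from the defects}
For $X\subset\Lambda$ put $X^+=\{y\in\Lambda:\dist(y,X)\leq\ell\}$.

\begin{lem}\label{lem:control}
Let $|E-E_0|\leq\Theta^{-4\ell}$ and
$X\subset\Lambda\setminus\mcD_{\ell,m}(\Lambda,E_0)$. Let
$u\in\ell^2(\Lambda)$ and $h=(H_\Lambda-E)u$. Then, for $x\in X$,
\begin{equation}\label{eq:control}
 |u(x)|\leq4\Theta^{\sqrt\ell}\|\one_{X^+}h\|
 +\max_{y\in X^+\setminus X}\Theta^{-m'|x-y|}|u(y)| .
\end{equation}
\end{lem}

\begin{proof}
Choose a cube $Q\subset\Lambda$ of side $\ell$ with $x\in Q$ and
$\dist(x,\Lambda\setminus Q)\geq\ell/3$. It is $(m,E_0)$-good. The resolvent
identity gives $\|G_Q(E)-G_Q(E_0)\|\leq\Theta^{-\ell}$, so \eqref{eq:good} holds
at $E$ up to a factor $2$. We have
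\[
 u(x)=\big(G_Q(E)\one_Qh\big)(x)
 -\sum_{z\in Q,\ y\in\Lambda\setminus Q}G_Q(E)(x,z)T(z,y)u(y).
\]
The sum has at most $2d\ell^{d-1}$ nonzero terms. In each of them
$\ell/3\leq|x-y|\leq\ell$ and $|x-z|\geq|x-y|-1\geq\ell/4$. As
$4d\ell^{d-1}\Theta\leq\Theta^{\sqrt\ell/3}$, we get
\[
 |u(x)|\leq2\Theta^{\sqrt\ell}\|\one_{X^+}h\|
 +\max_{y\in\Lambda,\ \ell/3\leq|x-y|\leq\ell}\Theta^{-m'|x-y|}|u(y)| .
\]
Apply this again at the maximizing point, for as long as that point is in $X$.
Each factor $\Theta^{-m'|x-y|}$ is at most $\frac12$. So the terms containing $h$
sum to at most the first term of \eqref{eq:control}, and the remainder tends to
zero if the procedure never stops. If it stops, the triangle inequality bounds
the remainder by the second term of \eqref{eq:control}.
\end{proof}

\begin{lem}\label{lem:decay}
Suppose that $|E-E_0|\leq\Theta^{-4\ell}$, that
$\#\mcD_{\ell,m}(\Lambda,E_0)\leq M$, and that
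$\|G_\Lambda(E)\|\leq\Theta^{\sqrt L}$. Then $\Lambda$ is
$(m-2\ell^{-1/2},E)$-good.
\end{lem}

\begin{proof}
Fix $y\in\Lambda$ and put
\[
 u=G_\Lambda(E)\delta_y,\qquad \phi(r)=\max_{|x-y|\geq r}|u(x)|,\qquad
 b=\lceil L^{3/4}\rceil .
\]
The annulus $X_j=\{x\in\Lambda:jb+\ell\leq|x-y|\leq(j+2)b\}$ misses the defect
set for all but at most $3M$ integers $j\geq1$. Fix such a $j$. Since
$y\notin X_j^+$, Lemma~\ref{lem:control} gives
\[
 |u(x)|\leq\Theta^{-m'(b-\ell)}\phi(jb)
 \qquad\text{if }|x-y|\in\{(j+1)b-1,(j+1)b\}.
\]
Let $\chi$ be the indicator of $\{|x-y|\geq(j+1)b\}$. Then
$\chi u=G_\Lambda(E)[T_\Lambda,\chi]u$, and the commutator involves only the
values of $u$ just estimated. Therefore
\[
 \phi((j+1)b)\leq2dL^{d/2}\Theta^{\sqrt L-m'(b-\ell)}\phi(jb)
 \leq\Theta^{2\sqrt L-m'b}\phi(jb).
\]
The function $\phi$ is nonincreasing and at most $\Theta^{\sqrt L}$. For
$n=|x-y|\geq L/4$ it follows that
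\begin{align*}
 \log_\Theta|u(x)|
 &\leq\sqrt L-(m'b-2\sqrt L)\Big(\frac nb-2-3M\Big)\\
 &\leq-m'n+2L^{-1/4}n+(2+3M)b+\sqrt L
 \leq-(m'-\ell^{-1/2})n .
\end{align*}
The last step uses $L^{1/4}\geq\ell^{2d+6}$.
\end{proof}

\section{The Wegner estimate}\label{sec:wegner}

\begin{prop}\label{prop:wegner}
Under \eqref{eq:parameters}, every $E_0\in I$ satisfies
\begin{equation}\label{eq:wegner}
 \P\Big(\#\mcD_{\ell,m}(\Lambda,E_0)\leq M,\ \
 \dist(E_0,\spec H_\Lambda)\leq2\Theta^{-\sqrt L}\Big)\leq e^{-\ell}.
\end{equation}
\end{prop}

The proof occupies this section. Call a potential on $\Lambda$
\textbf{resonant} if it belongs to the event in \eqref{eq:wegner}. There are
finitely many potentials on $\Lambda$. We can therefore fix $E\in I$ with
$|E-E_0|\leq\Theta^{-\sqrt L}$ such that $G=G_\Lambda(E)$ exists for all of them.
Lemma~\ref{lem:control} applies at $E$, and every resonant potential satisfies
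\begin{equation}\label{eq:G-large}
 \|G\|\geq\tfrac13\Theta^{\sqrt L}\geq\tfrac13\Theta^{\ell^{4d+12}} .
\end{equation}
We use the parameters
\begin{gather*}
 w_1=\ell^2,\qquad w=\ell^3,\qquad K=\ell^{3d+5},\qquad R=Kw,\\
 A=\Theta^\ell,\qquad \eta_1=\Theta^{-mw_1/2},\qquad \eta=\Theta^{-mw/2},\qquad
 a=\Theta^{-2\ell^2}.
\end{gather*}
Since $m\geq\frac12\ell^{-1/4}$, we have
\begin{equation}\label{eq:sizes}
 4L^{d/2}\Theta^{\sqrt\ell}\leq A,\qquad 12A^2\Theta\eta_1\leq1,\qquad
 12A\eta<a^2 .
\end{equation}

\subsection{Compressions of the Green function}
Fix a resonant potential and let $\mcD=\mcD_{\ell,m}(\Lambda,E_0)$.
Lemma~\ref{lem:control} with $X=\Lambda\setminus\mcD$ shows that
\begin{equation}\label{eq:codim}
 \|Gh\|\leq A\|h\|\qquad\text{whenever }Gh\text{ vanishes on }\mcD .
\end{equation}
In particular $\mcD\neq\varnothing$, by \eqref{eq:G-large}. Let $Z\subset\Z$ be
the set of first coordinates of the points of $\mcD$. For integers $r\geq0$ put
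\[
 \Lambda_r=\{x\in\Lambda:\dist(x_1,Z)>r\},\qquad \chi_r=\one_{\Lambda_r},\qquad
 G_r=\chi_rG\chi_r\ \text{ on }\ell^2(\Lambda_r).
\]
Take $X=\Lambda_{r+\ell}$ in Lemma~\ref{lem:control}. Then $X^+\subset\Lambda_r$,
and $\Lambda_{r+s}$ is at distance at least $s-\ell$ from $\Lambda\setminus X$.
For $s\geq w_1$ we have $L^{d/2}\Theta^{-m'(s-\ell)}\leq\Theta^{-ms/2}$, and so
\begin{equation}\label{eq:relative}
 \|\chi_{r+s}Gh\|\leq A\|h\|+\Theta^{-ms/2}\|\chi_rGh\|
 \qquad(s\geq w_1,\ h\in\ell^2(\Lambda)).
\end{equation}
Let $n(r)$ be the number of eigenvalues of $G_r$ of modulus greater than $2A$,
counted with multiplicity.

\begin{lem}\label{lem:count}
The function $n$ is nonincreasing, $n(0)\leq M$, and $n(R)\geq1$.
\end{lem}

\begin{proof}
Monotonicity is Cauchy interlacing. By \eqref{eq:codim}, we have
$\|G_0h\|\leq A\|h\|$ on a subspace of codimension at most $M$, so $n(0)\leq M$.

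Let $x\in\Lambda$ and $k=M(2R+1)\leq3\ell^{4d+10}$. Apply Lemma~\ref{lem:cone}
towards the farther of the two faces of $\Lambda$ normal to $e_1$. The points
$x^0,\ldots,x^k$ have distinct first coordinates, so one of them is in
$\Lambda_R$. With $B=\Theta^{4\ell^{4d+10}}$ we conclude that
\begin{equation}\label{eq:observe}
 \|Gh\|\leq B\big(\|\chi_RGh\|+\|h\|\big)\qquad(h\in\ell^2(\Lambda)).
\end{equation}
Suppose that $n(R)=0$. Taking $h$ supported in $\Lambda_R$ gives
$\|G\chi_R\|\leq B(2A+1)$. The adjoint $\chi_RG$ has the same norm. A second use
of \eqref{eq:observe} gives $\|G\|\leq4AB^2$, which contradicts
\eqref{eq:G-large}.
\end{proof}

The \textbf{type} of a resonant potential consists of the set $\mcD$ and the
sequence $(n(kw))_{0\leq k\leq K}$. By Lemma~\ref{lem:count}, the number of types
is at most
\begin{equation}\label{eq:types}
 (L^d+1)^M(K+2)^M\leq\exp(\ell^{d+3}).
\end{equation}
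From now on $\mcB$ is the set of all resonant potentials of one fixed type. The
sets $\Lambda_r$ are the same for all $V\in\mcB$.

Let $J_r\subset\Z$ be the set of first coordinates of the points of $\Lambda_r$.
Call $r\in\{0,w,\ldots,(K-1)w\}$ \textbf{regular} if $n(r)=n(r+w)$ and every
maximal interval of $J_r$ has at least $w$ points. The first condition fails at
most $M$ times. The set $J_0$ has at most $M+1$ maximal intervals, and each meets
$J_r$ in an interval. If that intersection has fewer than $w$ points, it is
disjoint from $J_{r+w}$. So the second condition fails at most $M+1$ times.
\emph{Hence at least $K/2$ values of $r$ are regular.}

\subsection{The resonant subspace}
Fix a regular $r$. For $V\in\mcB$ let $\mcN(V)\subset\ell^2(\Lambda_r)$ be the
span of the eigenvectors of $G_r$ whose eigenvalues have modulus greater than
$2A$. Its dimension $n(r)\geq1$ does not depend on $V\in\mcB$.

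\begin{lem}\label{lem:subspace}
Let $V\in\mcB$ and $v\in\mcN(V)$, $\|v\|\leq1$. Then $v=G_rh$ for some
$h\in\ell^2(\Lambda_r)$, and
\begin{equation}\label{eq:tails}
 \|h\|\leq\eta/A,\qquad \|\chi_{r+w_1}v\|\leq2\eta_1,\qquad
 \|\chi_{r+w}v\|\leq2\eta .
\end{equation}
Suppose also that $V'\in\mcB$, that $D=V'-V$ is supported in $\Lambda_r$, and
that $v'\in\mcN(V')$, $\|v'\|\leq1$. Then
\begin{equation}\label{eq:compare}
 \dist(v,\mcN(V'))\leq2\eta+2A\|Dv\|,\qquad |\langle v',Dv\rangle|\leq2\eta .
\end{equation}
\end{lem}

\begin{proof}
Since $n(r+w)=n(r)$, there is an $n(r)$-dimensional subspace of
$\ell^2(\Lambda_{r+w})$ on which $\|G_{r+w}f\|\geq2A\|f\|$. On this subspace,
\eqref{eq:relative} with $s=w$ gives $\|G_rf\|\geq(A/\eta)\|f\|$. By the min--max
principle, all $n(r)$ eigenvalues of $G_r$ on $\mcN(V)$ have modulus at least
$A/\eta$. This proves the bound on $h$. The other two bounds in \eqref{eq:tails}
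follow from \eqref{eq:relative} with $s=w_1$ and $s=w$.

Primes denote the objects attached to $V'$. The function $u=Gh$ equals $v$ on
$\Lambda_r$, so $(H'_\Lambda-E)u=h+Dv$. The right side is supported in
$\Lambda_r$, and therefore
\[
 v=G_r'(h+Dv).
\]
The norm of $G_r'$ on $\mcN(V')^\perp$ is at most $2A$, which gives the first
bound in \eqref{eq:compare}. For the second, write $v'=G_r'h'$ with
$\|h'\|\leq\eta/A$. Then $\langle v',h+Dv\rangle=\langle h',v\rangle$.
\end{proof}

Call a site $y\in\Lambda_{r+w_1}\setminus\Lambda_{r+w}$ \textbf{active} for
$V\in\mcB$ if $|v(y)|\geq a$ for some $v\in\mcN(V)$ with $\|v\|\leq1$. The next
lemma locates an active site, up to a short list, before the potential in
$\Lambda_{r+w_1}$ is known.

\begin{lem}\label{lem:list}
Let $\widehat V\in\mcB$. There is a set $Y$ with $\#Y\leq\ell^{2d+1}$ such that
every $V\in\mcB$ which agrees with $\widehat V$ outside $\Lambda_{r+w_1}$ has an
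active site in $Y$.
\end{lem}

\begin{proof}
Choose a unit vector $\widehat v\in\mcN(\widehat V)$ and $z\in\Lambda_r$ with
$|\widehat v(z)|\geq L^{-d/2}\geq1/A$. By \eqref{eq:tails} and \eqref{eq:sizes},
$z\notin\Lambda_{r+w_1}$. Put $Y=\{y:|y-z|\leq2w_1\}$, so that
$\#Y\leq\ell^{2d+1}$.

Let $V$ be as in the statement. Lemma~\ref{lem:subspace} gives
\[
 \dist(\widehat v,\mcN(V))\leq2\eta+4A\Theta\eta_1\leq\frac1{2A}.
\]
So the projection $v$ of $\widehat v$ onto $\mcN(V)$ has $\|v\|\leq1$ and
$|v(z)|\geq1/(2A)$. Write $v=G_rh$ as in Lemma~\ref{lem:subspace}.

Let $J$ be the maximal interval of $J_r$ containing $z_1$. It has at least $w$
points. Apply Lemma~\ref{lem:cone} to $u=Gh$, starting at $z$ and taking $w_1$
steps towards the farther end of $J$. The last point $y$ is in $Y$, and
$w_1\leq|y_1-z_1|\leq2w_1$. All integers within $w_1$ of $y_1$ belong to $J$, so
$y\in\Lambda_{r+w_1}$. Also $\dist(y_1,Z)\leq r+3w_1$, so
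$y\notin\Lambda_{r+w}$. Finally,
\[
 |v(y)|\geq\frac{\Theta^{-w_1}}{2A}-\eta\geq a .\qedhere
\]
\end{proof}

A change at an active site cannot be compensated farther from the defects.

\begin{lem}\label{lem:flip}
Let $y$ be active for $V\in\mcB$. Let $V'$ be a potential which agrees with $V$
outside $\{y\}\cup\Lambda_{r+w}$ and has $V_y'\neq V_y$. Then $V'\notin\mcB$.
\end{lem}

\begin{proof}
Suppose that $V'\in\mcB$. Put $D=V'-V$ and $\xi=D_y$, so that
$|\xi|\geq\Theta^{-1}$. Choose $v\in\mcN(V)$ with $\|v\|\leq1$ and
$|v(y)|\geq a$. For every $v'\in\mcN(V')$ with $\|v'\|\leq1$,
Lemma~\ref{lem:subspace} gives
\[
 |\xi\,v(y)v'(y)|\leq2\eta+4\Theta\eta^2\leq3\eta .
\]
Consequently
\begin{equation}\label{eq:small-at-y}
 |v'(y)|\leq3\Theta\eta/a,\qquad
 \|Dv'\|\leq3\eta/a+2\Theta\eta\leq4\eta/a .
\end{equation}
Exchanging $V$ and $V'$ in \eqref{eq:compare}, we get
$\dist(v',\mcN(V))\leq9A\eta/a$ for all such $v'$.

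Two orthogonal projections $P,P'$ of the same finite rank satisfy
$\|(1-P)P'\|=\|(1-P')P\|$. Since $\mcN(V)$ and $\mcN(V')$ have the same
dimension, it follows that $\dist(v,\mcN(V'))\leq9A\eta/a$. Apply
\eqref{eq:small-at-y} to the projection of $v$ onto $\mcN(V')$. This gives
\[
 a\leq|v(y)|\leq9A\eta/a+3\Theta\eta/a\leq12A\eta/a,
\]
contrary to \eqref{eq:sizes}.
\end{proof}

\subsection{Revealing the potential}
\begin{proof}[Proof of Proposition~\ref{prop:wegner}]
For $s\geq0$ let $\mcB_s$ be the set of potentials which agree outside
$\Lambda_s$ with some member of $\mcB$. These events decrease with $s$ and
contain $\mcB$. We claim that, for regular $r$,
\begin{equation}\label{eq:one-layer}
 \P(\mcB_{r+w})\leq\big(1+\varrho\ell^{-2d-1}\big)^{-1}\P(\mcB_{r+w_1}).
\end{equation}

Condition on the potential outside $\Lambda_{r+w_1}$, and suppose that it agrees
there with some $\widehat V\in\mcB$. Write $\widehat\P$ for the conditional law,
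and put $p=\widehat\P(\mcB_{r+w})$. Take $Y$ from Lemma~\ref{lem:list}. For
$y\in Y\cap\Lambda_{r+w_1}$, let $\mcX_y$ be the event that the potential agrees
outside $\Lambda_{r+w}$ with a member of $\mcB$ for which $y$ is active. Under
the conditioning these events cover $\mcB_{r+w}$. So one of them has
$\widehat\P(\mcX_y)\geq p\ell^{-2d-1}$.

Resample the variable $V_y$ independently. This preserves $\widehat\P$, and by
(A) it changes the value with probability at least $\varrho$, whatever the old
value was. By Lemma~\ref{lem:flip}, such a change moves every element of $\mcX_y$
out of $\mcB_{r+w}$. Hence $1-p\geq\varrho p\ell^{-2d-1}$, which proves
\eqref{eq:one-layer}.

Since $\mcB_{r+w_1}\subset\mcB_r$, we may multiply \eqref{eq:one-layer} over the
regular values of $r$:
\[
 \P(\mcB)\leq\big(1+\varrho\ell^{-2d-1}\big)^{-K/2}
 \leq\exp(-\varrho\ell^{d+4}/4).
\]
Summing over the types and using \eqref{eq:types} proves \eqref{eq:wegner}.
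\end{proof}

\section{Proof of Theorem~\ref{thm:criterion}}\label{sec:criterion}

With Proposition~\ref{prop:wegner} available, we follow the usual multiscale
scheme \cite{FS83,vDK89}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\ell_0$ be the scale in the hypothesis, and put
\[
 m_0=\ell_0^{-1/4},\qquad \ell_{k+1}=\ell_k^\alpha,\qquad
 m_{k+1}=m_k-2\ell_k^{-1/2}.
\]
Then $m_k\geq m_0/2\geq\frac12\ell_k^{-1/4}$ for every $k$.

\medskip
\noindent\textbf{Step 1: a fixed energy.}
We show that, for $k\geq1$, $E\in I$, and every cube $\Lambda$ of side
$L\leq\ell_k^{\alpha^2}$,
\begin{equation}\label{eq:few}
 \P\big(\#\mcD_{\ell_k,m_k}(\Lambda,E)>\ell_k^{d+2}\big)\leq\exp(-\ell_k^2).
\end{equation}
By hypothesis if $k=1$, and by induction otherwise, \eqref{eq:criterion} holds
for the pair $(\ell_{k-1},m_{k-1})$. Proposition~\ref{prop:wegner} and
Lemma~\ref{lem:decay} then show that each cube of side $\ell_k$ is $(m_k,E)$-bad
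with probability at most $p_k=2\exp(-\ell_{k-1}^{1/10})$.

Take a maximal family of disjoint bad cubes in $\Lambda$. Their threefold
enlargements cover the defect set. On the event in \eqref{eq:few}, the family
therefore has more than $3^{-d}\ell_k^2$ members. Disjoint cubes are independent,
and $L^dp_k\leq\exp(-3^d)$ if $\ell_*$ is large. So the probability is at most
$(L^dp_k)^{3^{-d}\ell_k^2}\leq\exp(-\ell_k^2)$.

\medskip
\noindent\textbf{Step 2: all energies at once.}
Let $n=|x-y|$ be large, depending now on $\Theta$ and $\ell_0$ as well. Let
$L\in\{n-1,n\}$ be odd. The cubes $\Lambda^x,\Lambda^y$ of side $L$ centred at
$x,y$ are disjoint. Choose $k\geq1$ so that $\ell=\ell_k$ satisfies
$\ell^\alpha\leq L<\ell^{\alpha^2}$. Fix a $\Theta^{-4\ell}$-net of $I$ with at
most $\Theta^{5\ell}$ points. Let $\Omega_{xy}$ be the event that
\begin{itemize}
\item $\#\mcD_{\ell,m_k}(\Lambda^x,E_0)$ and $\#\mcD_{\ell,m_k}(\Lambda^y,E_0)$
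are at most $\ell^{d+2}$ for every $E_0$ in the net;
\item $\dist(\spec H_{\Lambda^x},\spec H_{\Lambda^y})>2\Theta^{-\sqrt L}$.
\end{itemize}
To estimate the second condition, fix the potential in $\Lambda^x$. Then apply
\eqref{eq:wegner} and \eqref{eq:few} to $\Lambda^y$ at each eigenvalue of
$H_{\Lambda^x}$. We obtain
\begin{equation}\label{eq:two-cubes}
 \P(\Omega_{xy}^c)\leq2\Theta^{5\ell}e^{-\ell^2}+L^d(e^{-\ell}+e^{-\ell^2})
 \leq\exp(-n^\zeta),\qquad \zeta=\frac1{2\alpha^2}.
\end{equation}
On $\Omega_{xy}$, Lemma~\ref{lem:decay} shows that for every $E\in I$ at least
one of the two cubes is $(m_0/2,E)$-good.

\medskip
\noindent\textbf{Step 3: localization.}
Work on $\Omega_{xy}$. Let $S$ be the set of sites which are outside $\Lambda^x$
and adjacent to it, or outside $\Lambda^y$ and adjacent to it. Thus
$\#S\leq4dL^{d-1}$. Let $\Lambda'$ be a cube containing $\Lambda^x$, $\Lambda^y$
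and $S$. If $\psi$ is an eigenfunction of $H_{\Lambda'}$, the boundary formula in
the good cube gives
\[
 |\psi(x)\psi(y)|\leq\Theta^{-m_0(L-1)/4}\big(|\psi(x)|+|\psi(y)|\big)
 \sum_{z\in S}|\psi(z)| .
\]
Sum over an orthonormal eigenbasis and use the Cauchy--Schwarz inequality. For
continuous $g$ with $|g|\leq1$ we find
\[
 |\langle\delta_x,g(H_{\Lambda'})\delta_y\rangle|
 \leq8dL^{d-1}\Theta^{-m_0(L-1)/4}\leq e^{-m_0n/4}.
\]
As $\Lambda'\uparrow\Z^d$, the operators $g(H_{\Lambda'})$ converge strongly to
$g(H)$. Let $\Gamma(x,y)\leq1$ be the total variation of the spectral measure of
$H$ for the pair $\delta_x,\delta_y$. We have shown that
$\Gamma(x,y)\leq e^{-m_0n/4}$ on $\Omega_{xy}$. With \eqref{eq:two-cubes}, this
proves the dynamical bound.

By the Borel--Cantelli lemma, almost surely $\Gamma(x,\cdot)$ decays
exponentially for every $x$. Each orbit $\{e^{-itH}\delta_x:t\in\R\}$ is then
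precompact, so the spectrum is pure point by the RAGE theorem. For an eigenvalue
$E$, the vectors $\one_{\{E\}}(H)\delta_x$ decay exponentially and span a dense
subspace of the eigenspace. The Gram--Schmidt process gives the required basis.
\end{proof}

\section{Proof of Theorem~\ref{thm:large}}\label{sec:large}

\subsection{Separation of cluster spectra}

\begin{lem}\label{lem:generic}
Let $q\geq L$. For generic $q$-periodic $W$ there are $c,\varepsilon_0>0$ such
that
\[
 \dist\big(\spec(\Delta_F+\varepsilon W),\spec(\Delta_{F'}+\varepsilon W)\big)
 >2c\varepsilon\qquad(0<\varepsilon\leq\varepsilon_0)
\]
for all disjoint nonempty sets $F,F'$ which lie in a common cube of side $L$.
\end{lem}

\begin{proof}
For $\mu\in\spec\Delta_F$, let $W_{F,\mu}$ be the compression of $W$ to
$\ker(\Delta_F-\mu)$. By first-order perturbation theory, the eigenvalues of
$\Delta_F+\varepsilon W$ have the form
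\[
 \mu+\varepsilon\nu+O(\varepsilon^2),\qquad
 \mu\in\spec\Delta_F,\quad \nu\in\spec W_{F,\mu}.
\]
There are finitely many pairs $(F,F')$ up to translation by $q\Z^d$. So it is
enough that $W_{F,\mu}$ and $W_{F',\mu}$ have no common eigenvalue whenever
$\mu\in\spec\Delta_F\cap\spec\Delta_{F'}$.

This says that the resultant of their characteristic polynomials is nonzero. The
resultant is a polynomial in $W$ with algebraic coefficients. The points of
$F\cup F'$ are distinct modulo $q\Z^d$, so some $q$-periodic $W$ equals $1$ on
$F$ and $0$ on $F'$. The resultant is nonzero at this $W$. The product of the
finitely many resultants is the required polynomial.
\end{proof}

\subsection{The initial scale}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Put $\varrho=1-\max_a\P(\omega_0=a)$. A \emph{cluster} is a nearest-neighbour
connected component of a set $\{x:\omega_x=a\}$. By \eqref{eq:subcritical} and
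exponential decay in subcritical percolation \cite{Men86,AB87}, the cluster of a
given site has diameter at least $s$ with probability at most $C_1e^{-c_1s}$. Fix
$\ell\geq\ell_*(d,\varrho)$, large in terms of $\tau$ and the law of $\omega_0$,
and put $L=\ell^\alpha$. For every cube $\Lambda$ of side $L$, with probability
at least $1-\exp(-\ell^{1/10})$,
\begin{equation}\label{eq:small-clusters}
 \text{every cluster meeting $\Lambda$ has diameter at most }\ell^{1/5}.
\end{equation}

Let $q\geq L$, and take $W,c,\varepsilon_0$ as in Lemma~\ref{lem:generic}, with
$\varepsilon_0\|W\|_\infty\leq1$. Let $\lambda$ be large and
$\lambda^{-\tau}\leq\varepsilon\leq\varepsilon_0$. Then
$V=\lambda\omega+\varepsilon W$ satisfies (A) with
$\Theta=4(\|\omega_0\|_\infty+1)\lambda$. Below, $C$ denotes constants independent
of $\lambda$, $\varepsilon$, $E$, $\Lambda$ and $\omega$. We show that
\eqref{eq:small-clusters} implies
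\begin{equation}\label{eq:goal}
 \#\mcD_{\ell,\ell^{-1/4}}(\Lambda,E)\leq(3\ell)^d\qquad\text{for every }E.
\end{equation}
Theorem~\ref{thm:criterion} then finishes the proof.

Fix $E$, and let $b$ be a value of $\omega_0$ which minimizes $|\lambda b-E|$.
Call a cube $Q\subset\Lambda$ of side $\ell$ \emph{tuned} if the set
$F=\{x\in Q:\omega_x=b\}$ is nonempty and
\[
 \dist\big(E-\lambda b,\spec(\Delta_F+\varepsilon W)\big)\leq c\varepsilon .
\]
By Lemma~\ref{lem:generic}, any two tuned cubes intersect. Their union thus has
at most $(3\ell)^d$ sites. It remains to show that a cube $Q$ which is not tuned
is good.

Write $H_Q=H^\circ+U$, where $U$ is the hopping between neighbours with different
values of $\omega$. Then $\|U\|\leq2d$, and $H^\circ$ does not couple different
clusters. Split $G^\circ=(H^\circ-E)^{-1}$ as $G'+G''$, where $G'$ acts on $F$
and $G''$ acts on $Q\setminus F$. Since $Q$ is not tuned, and by the choice
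of $b$,
\[
 \|G'\|\leq(c\varepsilon)^{-1}\leq C\lambda^{\tau},\qquad
 \|G''\|\leq C\lambda^{-1},\qquad G'UG'=0 .
\]
Hence, for large $\lambda$,
\[
 \|(UG^\circ)^2\|\leq C\lambda^{\tau-1}\leq\Theta^{-(1-\tau)/2}.
\]
So the series $G_Q(E)=\sum_{k\geq0}(-1)^kG^\circ(UG^\circ)^k$ converges, and its
$k$th term has norm at most $\Theta^{3-(1-\tau)k/4}$. By
\eqref{eq:small-clusters}, the $(x,y)$ entry of this term vanishes unless
$|x-y|\leq2(k+1)\ell^{1/5}$. Therefore
\[
 \|G_Q(E)\|\leq\Theta^4,\qquad
 |G_Q(E)(x,y)|\leq\Theta^{4-(1-\tau)\ell^{-1/5}|x-y|/8}.
\]
As $\ell$ is large in terms of $\tau$, these bounds imply \eqref{eq:good} with
$m=\ell^{-1/4}$. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:chains}}\label{sec:chains}

Let $h_n$ be the restriction of the one-dimensional operator
$\Delta_1+\lambda\omega$ to an interval of $n$ sites. Let $I$ be a compact
interval. We use the following known facts.
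\begin{itemize}
\item[(a)] The Lyapunov exponent $\gamma(E)$ is continuous and positive on $I$;
see \cite{CKM87}.
\item[(b)] For every $\beta>0$ there is $c>0$ such that, for all large $n$ and
uniformly in $E\in I$,
\[
 \P\Big(\big|\tfrac1n\log|\det(h_n-E)|-\gamma(E)\big|>\beta\Big)\leq e^{-cn};
\]
see \cite{Tsa99,JZ19}.
\item[(c)] There is $c>0$ such that, for all large odd $n$ and uniformly in
$E\in I$,
\[
 \P\big(\dist(E,\spec h_n)\leq e^{-\sqrt n}\big)\leq e^{-c\sqrt n};
\]
see \cite[Theorem 4.1]{CKM87}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:chains}]
Choose $\Theta$ and $\varrho$ so that $V=\lambda\omega$ satisfies (A), and let
$I=[-\Theta/2,\Theta/2]$. Put $\gamma_0=\frac12\min_I\gamma>0$.

For $x\leq y$, Cramer's rule expresses $|(h_\ell-E)^{-1}(x,y)|$ as the modulus of
the product of the determinants to the left of $x$ and to the right of $y$,
divided by $|\det(h_\ell-E)|$. Fix a small $\beta>0$. Use (b) for determinants of
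size $n\geq\beta\ell$, and the bound $\Theta^n$ for the shorter ones. Together
with (c), this shows that for large odd $\ell$ and each $E\in I$,
\begin{equation}\label{eq:chain-good}
 \|(h_\ell-E)^{-1}\|\leq e^{\sqrt\ell},\qquad
 |(h_\ell-E)^{-1}(x,y)|\leq e^{-\gamma_0|x-y|}\quad(|x-y|\geq\ell/4)
\end{equation}
with probability at least $1-e^{-c\sqrt\ell}$, for some $c>0$ independent of
$E$ and $\ell$.

Fix a large odd $\ell\geq\ell_*(d,\varrho)$, and let $\Lambda$ be a cube of side
$\ell^\alpha$. With probability at least
$1-\ell^{\alpha d}e^{-c\sqrt\ell}\geq1-\exp(-\ell^{1/10})$, the bounds
\eqref{eq:chain-good} hold on every segment of $\ell$ sites in $\Lambda$ parallel
to $e_1$. Work on this event, and let $Q\subset\Lambda$ be a cube of side $\ell$.

For $\kappa=0$, the operator $H_Q$ is a direct sum over such segments. So $G_Q(E)$
satisfies \eqref{eq:good} with $m=\ell^{-1/4}$, even with both right sides
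halved. For $|\kappa|\leq\kappa_0:=\Theta^{-4\ell}$, the resolvent identity shows
that $G_Q(E)$ changes in norm by at most
$4d\,\Theta^{2\sqrt\ell-4\ell}\leq\frac12\Theta^{-\ell}$. Hence $Q$ is still good,
and the defect set is empty. Theorem~\ref{thm:criterion} applies.
\end{proof}

\end{document}
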